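\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\oo}{\mathcal O}
\newcommand{\dd}{\mathcal D}
\newcommand{\mi}{\widetilde M}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Homeo}{\mathrm{Homeo}_+}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Rigidity of the circle at infinity of a pseudo-Anosov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent
{\bf Abstract} $-$
The fundamental group of a closed orientable $3$-manifold with a pseudo-Anosov flow acts on the ideal circle of the orbit space. We determine when this action is rigid among all actions by homeomorphisms of the circle. Leaving aside $\R$-covered Anosov flows, it is rigid if and only if no point of the circle is an ideal point of infinitely many leaves. The condition always holds in atoroidal manifolds. In particular the universal circle of a transversely orientable $\R$-covered foliation in a hyperbolic $3$-manifold cannot be deformed. When the condition fails, the action is a limit of actions obtained by Dehn filling.
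}

\section{Introduction}

A pseudo-Anosov flow $\Phi$ in a closed $3$-manifold $M$ produces an action of $G=\pi_1(M)$ on a circle. The orbit space of the lifted flow is a plane with two transverse singular foliations, and this plane has a natural ideal circle $S$ \cite{Fe4}. The action on $S$ carries a great deal of information. It determines the flow up to orbit equivalence \cite{BFM,BBM}. If $M$ is atoroidal, it is a universal circle for every taut foliation almost transverse to the flow \cite{LMT}. For many flows the sphere at infinity of $M$ is an equivariant quotient of $S$ \cite{Fe4}.

The question we study is whether this action can be deformed. We assume throughout that $M$ is orientable, so the action is a point $\rho$ of the space $\Hom(G,\Homeo(S))$, which has the topology of uniform convergence on generators. We also exclude $\R$-covered Anosov flows, that is, suspension Anosov flows and skew Anosov flows, for which $\rho$ has a finite orbit. In all other cases $\rho$ is minimal \cite{Bon,BBM}. An action $\rho'$ is then {\em semiconjugate} to $\rho$ if there is a continuous, monotone, degree one map $h\colon S\to S$ with
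$$h\circ\rho'(g)\ =\ \rho(g)\circ h\qquad\text{for all } g \text{ in } G.$$
Following \cite{Ma-Wo}, we call $\rho$ {\em rigid} if the set of such $\rho'$ is open. This set is always closed and connected, so for a rigid action it is an entire connected component of $\Hom(G,\Homeo(S))$. No regularity is imposed on the perturbations.

The model for this property is a cocompact Fuchsian surface group, which is rigid by Matsumoto's theorem \cite{Mat}. Mann \cite{Man} extended this to lifts to finite covers of the circle, and Mann and Wolff \cite{Ma-Wo} showed that surface groups have no other rigid actions. For flows and foliations in $3$-manifolds we know of the following results:
1) If $\Phi$ is the suspension of a pseudo-Anosov map of a hyperbolic surface, rigidity follows from Matsumoto's theorem applied to the fiber, whose group is normal in $G$;
2) Bowden and Mann \cite{Bo-Ma} proved rigidity for the slithering action of a skew Anosov flow, which is the natural replacement for $\rho$ in that case;
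3) Calegari \cite{Cal} proved that the universal circle of an $\R$-covered foliation in an atoroidal manifold is unchanged when the foliation is deformed through $\R$-covered foliations.
The recent finiteness theorems of Gabai and Li \cite{Ga-Li} and of Landry and Taylor \cite{La-Ta} compare flows with other flows, and leave open what an arbitrary action near $\rho$ can be. There is also a stability theory for expanding actions and for boundaries of hyperbolic groups \cite{Su,KKL,Bo-Ma,MMW1}. However $\rho$ is not a convergence action, and in our setting $G$ need not be hyperbolic.

It turns out that there is exactly one obstruction to rigidity. A point of $S$ is a {\em cusp} if it is an ideal point of infinitely many leaves. We will see that there are finitely many orbits of cusps. The stabilizer of a cusp $\zeta$ contains $\Z^2$, and it has a central element $t_\zeta$ whose only fixed point is $\zeta$.

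\vskip .1in
\noindent
{\bf Main theorem} $-$ {\em Let $\Phi$ be a pseudo-Anosov flow in a closed orientable $3$-manifold, which is not an $\R$-covered Anosov flow. The action $\rho$ on its ideal circle is rigid if and only if there are no cusps. More precisely, let $\zeta_1,\dots,\zeta_k$, $k\geq0$, represent the orbits of cusps.

\smallskip
{\rm (a)} An action $\rho'$ sufficiently close to $\rho$ is semiconjugate to $\rho$ if and only if each $\rho'(t_{\zeta_i})$ has a fixed point. The semiconjugacy tends to the identity as $\rho'$ tends to $\rho$.

\smallskip
{\rm (b)} If $\zeta$ is a cusp, then $\rho$ is a limit of actions in which $t_\zeta$ is non trivial and has finite order.}
\vskip .1in

The flow may have perfect fits, and it need not be transitive or quasigeodesic. Cusps do occur. The orbit space of the Bonatti--Langevin flow \cite{Bo-La} contains a chain of lozenges in which every side of every lozenge is shared with another one \cite{BFM}, and any ideal vertex of such a chain is a cusp. On the other hand there are no cusps if $M$ is {\em atoroidal}, that is, if $G$ contains no $\Z^2$. This gives:

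\vskip .1in
\noindent
{\bf Corollary A} $-$ {\em Let $M$ be closed, orientable and atoroidal. For every pseudo-Anosov flow in $M$ other than an $\R$-covered Anosov flow, the semiconjugacy class of the ideal circle action is an open connected component of $\Hom(G,\Homeo(S^1))$. Two such flows which give the same component are orbit equivalent, up to reversing the flow direction.}

\vskip .1in
\noindent
{\bf Corollary B} $-$ {\em The action on the universal circle of a transversely orientable $\R$-covered foliation in a closed orientable hyperbolic $3$-manifold is rigid.}
\vskip .1in

The plan for part (a) comes from Fenley's proof that an $\R$-covered foliation has only one regulating pseudo-Anosov flow \cite{Fe5}. He compactifies the orbit spaces of two flows by the same circle, recognizes closed orbits by their attracting and repelling fixed points in that circle, matches the periodic data of the two flows, and extends by density. Here the second action comes with no flow, no plane and no laminations. An attracting fixed point does survive a small perturbation, so we can still carry a dense invariant set $X$ of ideal points of periodic leaves to the perturbed circle. The difficulty is to see that its circular order is preserved. This is an infinite set of conditions, while a neighborhood of $\rho$ controls only finitely many.

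The main step is to show that finitely many are enough. After recalling background in section 2, we prove in section 3 that for a suitable $X$, every arc with endpoints in $X$ is a concatenation of translates of finitely many arcs. This uses the flow in $\mi$, and not only the orbit space. A result in the same spirit is the theorem of Frankel, Schleimer and Segerman \cite{FSS} that a veering triangulation is compatible with only one circular order. In section 4 we show that each point of $X$ is either a cusp or an attracting fixed point of a generator of its stabilizer. Section 5 constructs the semiconjugacy and proves the corollaries. In the presence of cusps, part (a) is analogous to the relative stability theorem of Mann, Manning and Weisman \cite{MMW2}.

Part (b) is proved in section 6. We divide the orbit space by the normal closure of a large power of $t_\zeta$ and fill in the punctures with prong singularities. The result is a new foliated plane, whose rays give the new action. The model is group theoretic Dehn filling \cite{DGO}, and we control the normal closure by a theorem of Clay and Mangahas \cite{Cl-Ma}.

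\section{General facts about the orbit space and its ideal circle}

From now on $\Phi$ is as in the main theorem. Pseudo-Anosov flows are meant in the topological sense: Anosov flows are included and $1$-prongs are not allowed. Such a flow is expansive. Let $\Theta\colon\mi\to\oo$ be the projection to the orbit space and let $\dd=\oo\cup S$ be the compactification of \cite{Fe4}. It is a closed disk on which $G$ acts preserving orientation. By a {\em leaf} we mean a stable or unstable leaf in $\oo$. It is {\em regular} if it has no singular point. We use the same letter for a point of $\oo$ and for the corresponding orbit in $\mi$.

A {\em line leaf} of a leaf $\ell$ is the boundary of a component of $\oo-\ell$, and it {\em faces} whatever lies in this component. Rays in leaves are considered up to sharing a subray. A {\em perfect fit rectangle} is a properly embedded, product foliated rectangle with one vertex removed. The two rays adjacent to the missing vertex make a {\em perfect fit}. The stable and unstable prongs at a point cut $\oo$ into {\em quadrants}. A {\em lozenge} with corners $z,z'$ is a product foliated region bounded by two adjacent prongs at $z$ and two adjacent prongs at $z'$, which make perfect fits in pairs.

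We use the following known facts. A general reference is \cite{Ba-Ma}.

\begin{itemize}
\item[(F1)] A stable and an unstable leaf meet at most once. The stabilizer of a stable leaf $\ell$ is trivial or infinite cyclic. In the second case $\ell$ is {\em periodic}, and it contains a unique orbit invariant under the stabilizer. We call this orbit the {\em core} of $\ell$. Compact subsets of $\Theta^{-1}(\ell)$ converge to the core in forward time. Periodic stable leaves are dense. Singular leaves are periodic and form finitely many $G$-orbits. A non trivial element which fixes a point of $\oo$ and its prongs expands the prongs of one foliation and contracts those of the other.

\item[(F2)] \cite{Fe4} Every ray converges to a point of $S$. Distinct rays of a leaf have distinct ideal points, and two distinct leaves with a common ideal point are disjoint. Two rays have the same ideal point if and only if they are connected by a finite sequence of rays, each making a perfect fit with the next.

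\item[(F3)] \cite{Fe1} Distinct stable leaves $\ell,\ell'$ are {\em non separated} if a sequence of regular stable leaves converges both to a line leaf $f$ of $\ell$ and to a line leaf $f'$ of $\ell'$. Such leaves are periodic and form finitely many $G$-orbits. The line leaves in the limit of the sequence are ordered along the approximating leaves. Only finitely many of them, $f=f_0,f_1,\dots,f_k=f'$, occur from $f$ to $f'$, and the adjacent ends of $f_i$ and $f_{i+1}$ have the same ideal point.

\item[(F4)] \cite{Fe3} Given two stable leaves, the set formed by them and by the stable leaves separating them is a finite union of compact intervals of the leaf space, some of which may be points. The last leaf of each interval is non separated from the first leaf of the next one.

\item[(F5)] \cite{BFM,BBM} Let $g\neq1$ fix a point $z$ of $\oo$ and all its prongs, and let $Q$ be a quadrant at $z$ which contains no lozenge with corner $z$. Then $g$ fixes no point in the interior of the ideal arc of $Q$, and it moves these points towards the ideal point of the expanded prong.

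\item[(F6)] \cite{Bon,BBM} The action $\rho$ of $G$ on $S$ is minimal.
\end{itemize}

We call the non separated pairs in (F4) the {\em jumps} between the two given leaves. No stable leaf separates two non separated leaves. Hence two non separated leaves which both separate $\ell$ from $\ell'$ form one of the finitely many jumps between $\ell$ and $\ell'$. For the same reason no unstable leaf meets two non separated stable leaves.

\section{Marked leaves and subdivision of arcs}

A {\em box} is a compact flow box $B$ in $\mi$ whose projection $\Theta(B)$ is either a product foliated rectangle, or a union of $2p$ such rectangles arranged around a $p$-prong point. Each orbit in $\Theta(B)$ meets $B$ in one segment. If a regular unstable leaf meets the interior of $\Theta(B)$, then it meets $\Theta(B)$ in a segment with endpoints in two stable sides.

Fix a $G$-invariant family of boxes with finitely many orbits, whose interiors cover $\mi$. Only these boxes will be used. By (F1) we can choose them so that all stable sides are in periodic leaves. There is $\epsilon>0$ so that any orbit is a concatenation of segments $\sigma_n$, $n\in\Z$, with the $\epsilon$-neighborhood of $\sigma_n$ contained in a box $B_n$. We call $(B_n)$ a {\em string} along the orbit. By expansivity we can take the boxes so small that no other orbit meets all the boxes of a string. Scale the metric so that boxes have diameter at most $1$.

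A stable leaf is {\em marked} if it contains a stable side of some $\Theta(B)$, or is singular, or is non separated from another leaf. Marked leaves are periodic and form finitely many $G$-orbits. A point of $\oo$ is marked if its stable leaf is, and its core is the core of this leaf. Let
$$X\ =\ \{\,\text{ideal points of marked leaves}\,\}\ \subset\ S.$$
This is a finite union of $G$-orbits, and it is dense by (F6).

\begin{lemma}\label{chain}
There is $C>0$ with the following property. Let $u$ be a regular unstable leaf, ordered as a line. Then marked points are dense in $u$. If $y<y'$ are marked points of $u$, there are marked points $y=y_0<y_1<\dots<y_m=y'$ of $u$ so that the cores of $y_i$ and $y_{i+1}$ come within distance $C$ of each other in $\mi$.
\end{lemma}

\begin{proof}
Given $R>0$, say that a marked point $x$ of $\Theta(B)$ is {\em anchored} at the box $B$ if the orbit $x$ stays within $R$ of the core of $x$ from the time it enters $B$. There are finitely many $G$-orbits of pairs of intersecting boxes. So by (F1) we can fix $R$ so that a point $x$ of $\Theta(B)$ is anchored at $B$ whenever it lies in a stable side of $\Theta(B')$ for some box $B'$ meeting $B$. This includes the case $B'=B$. Let $C=2R+4$. A {\em chain} is a finite monotone sequence of marked points of $u$, with consecutive cores within $C$. Write $I(B)=u\cap\Theta(B)$.

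\vskip .08in
\noindent
\underline{Claim} $-$ Let $x,z$ be distinct marked points of $I(B)$, with $x$ anchored at $B$. Then there is a chain from $x$ to $z$.
\vskip .08in

By symmetry assume that $z<x$. Let $B_0=B$, and let $B_1,B_2,\dots$ be the forward part of a string along the orbit $z$, starting at a point of $B$. For $n\geq1$ the point $z$ is interior to $I(B_n)$. Let $b_n$ be the upper endpoint of $I(B_n)$ and put
$$x_0=x,\qquad x_n=\min(x_{n-1},b_n).$$
Then $x_n>z$, the point $x_n$ is in $I(B_n)$, and it is anchored at some $B_k$ with $k\leq n$.

We check that the core of $x_n$ is within $R+1$ of $B_n$. This is clear if $B_k$ meets $B_n$. Otherwise all orbits in the segment $[z,x_n]$ meet the two disjoint boxes $B_k,B_n$, and by continuity they all do so in the same order. The orbit $z$ meets $B_k$ first, hence so does $x_n$. Therefore $x_n$ is within $R$ of its core when it crosses $B_n$.

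Consecutive boxes intersect, so the cores of $x_n$ and $x_{n+1}$ are within $C$. The orbit $z$ is forward asymptotic to its core, so for large $n$ this core is within $1$ of $B_n$. After deleting repetitions, $x_0,\dots,x_n,z$ is a chain. This proves the claim.

\vskip .08in
Now let $y<y'$ be any two points of $u$, and let $(B_n)$ be a string along $y$. The two orbits are backward asymptotic, so $y'$ is in $I(B_n)$ for all very negative $n$. This cannot hold for every $n$. Choose $k$ with $y'$ in $I(B_k)$ but not in $I(B_{k+1})$, and let $x$ be the upper endpoint of $I(B_{k+1})$. Then $x$ is marked and $y<x<y'$, which proves density. In addition $x$ is anchored at $B_k$. If $y,y'$ are marked, the claim applied to $B_k$ gives chains from $x$ to $y$ and from $x$ to $y'$. Together they form the required sequence.
\end{proof}

A closed arc of $S$ with distinct endpoints is {\em basic} if its endpoints are ideal points of marked leaves, possibly equal, whose cores come within $C$ of each other. The cores are the lifts of finitely many closed orbits, and a leaf has finitely many ideal points. Hence {\em there are finitely many $G$-orbits of basic arcs}. An arc is {\em tiled} if it is a point or a finite union of basic arcs with disjoint interiors.

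\begin{proposition}\label{tile}
Every closed arc of $S$ with endpoints in $X$ is tiled.
\end{proposition}

\begin{proof}
Given distinct stable leaves $\ell,\ell'$, consider their line leaves which face each other. The part of $\dd$ between these line leaves meets $S$ in two closed arcs, which may be points. We call them the {\em flanks} of $(\ell,\ell')$. An arc between two ideal points of a single marked leaf is tiled. An arc from an ideal point of $\ell$ to an ideal point of $\ell'$ consists of a flank and at most two arcs of that kind. So it is enough to show that every pair of distinct marked leaves is {\em good}, meaning that both flanks are tiled.

Suppose that a marked leaf $m$ separates $\ell$ from $\ell'$. Each flank of $(\ell,\ell')$ is the concatenation of a flank of $(\ell,m)$, a possibly degenerate arc between ideal points of $m$, and a flank of $(m,\ell')$. Therefore
$$(\ell,m)\ \text{ and }\ (m,\ell')\ \text{ good}\quad\Longrightarrow\quad(\ell,\ell')\ \text{ good}.\eqno(*)$$

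\noindent
\underline{Case 1} $-$ A regular unstable leaf meets both $\ell$ and $\ell'$.

Apply lemma \ref{chain} to the two intersection points. The stable leaves of $y_i$ and $y_{i+1}$ form a good pair, since their flanks are basic arcs or points. The leaf of $y_i$ separates the earlier leaves from the later ones, so $(*)$ applies.

\vskip .08in
\noindent
\underline{Case 2} $-$ $\ell$ and $\ell'$ are non separated.

Let $f_0,\dots,f_k$ be as in (F3). They are all in marked leaves. Take segments of regular unstable leaves which end at $f_0$ and $f_k$ respectively, on the side of the approximating leaves. Every stable leaf which crosses the first segment close enough to $f_0$ also crosses the second. By lemma \ref{chain} we can choose one such leaf $m$ which is marked. The leaves $f_0,f_1,\dots,f_k,m$ occur in this circular order around the region that they bound.

One flank of $(\ell,\ell')$ is the union of the arcs cut off by $f_1,\dots,f_{k-1}$, because adjacent ends have the same ideal point. It is a point if $k=1$. These arcs are basic. The other flank is the concatenation of a flank of $(\ell,m)$, an arc between ideal points of $m$, and a flank of $(m,\ell')$. It is tiled by case 1.

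\vskip .08in
\noindent
\underline{Case 3} $-$ The general case.

The endpoints of the intervals given by (F4) are marked. By $(*)$ and case 2 we may assume that there is a single interval $J$. A regular leaf in $J$ has a neighborhood in $J$ whose leaves all meet one regular unstable leaf. For a singular leaf the same is true of each one sided neighborhood. Singular leaves are marked, and marked leaves are dense in $J$. By compactness $J$ can be subdivided at finitely many marked leaves so that case 1 applies to each piece. We conclude by $(*)$.
\end{proof}

\section{Action of the stabilizers of ideal points}

For $\xi$ in $S$ let $G_\xi$ be its stabilizer. The rays with ideal point $\xi$ are linearly ordered by their position in the disk, and $G_\xi$ preserves this order. Two rays which make a perfect fit are adjacent in the order. By (F2) the order is that of an interval of $\Z$, and the rays are alternately stable and unstable.

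\begin{proposition}\label{attract}
Let $\xi$ be a point of $X$ which is not a cusp. Then $G_\xi$ is infinite cyclic, and $\xi$ is an attracting fixed point for one of its generators.
\end{proposition}

\begin{proof}
Let $r$ be a prong with ideal point $\xi$, starting at the periodic point $z$ of a marked leaf. Only finitely many rays end at $\xi$, so $G_\xi$ preserves each of them. Hence $G_\xi$ is the stabilizer of $r$, which is infinite cyclic by (F1). Let $g$ be the generator which expands $r$. It preserves orientation, so it fixes all prongs at $z$.

Choose a side of $r$, and let $Q$ be the quadrant at $z$ on this side. If $Q$ contains no lozenge with corner $z$, then (F5) shows that $\xi$ attracts on this side. Otherwise $g$ preserves the lozenge. It fixes the opposite corner $z_1$, and the prong $r_1$ at $z_1$ which makes a perfect fit with $r$. The leaves crossing $r$ are pushed by $g$ towards $r_1$. So $g$ contracts the other side of the lozenge at $z_1$, and therefore it expands $r_1$. Now repeat the argument with $z_1$, $r_1$ and the quadrant on the other side of $r_1$. The rays $r,r_1,\dots$ are distinct and all end at $\xi$, so the process stops. Hence $\xi$ attracts on the chosen side, which was arbitrary.
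\end{proof}

\begin{proposition}\label{cusp}
Let $\zeta$ be a cusp. The stable leaves with ideal point $\zeta$ form a sequence $(\ell_n)_{n\in\Z}$ in which consecutive leaves are non separated. In particular $\zeta$ is in $X$. The group $G_\zeta$ is isomorphic to $\Z\rtimes\Z$, and it has a central element $t_\zeta$ which shifts the sequence non trivially. The only fixed point of $t_\zeta$ in $S$ is $\zeta$.
\end{proposition}

\begin{proof}
Number the stable rays $r_n\subset\ell_n$ ending at $\zeta$ by an infinite interval of $\Z$. The rays $r_n,r_{n+1}$ make perfect fits with the same unstable ray, from opposite sides. The stable leaves which cross this ray far out converge to both, so $\ell_n,\ell_{n+1}$ are non separated. By (F3) two of the rays $r_n$ are in the same $G$-orbit. An element taking one to the other fixes $\zeta$ and shifts the sequence, so the index set is $\Z$. The kernel of the shift homomorphism $G_\zeta\to\Z$ is the stabilizer of $r_0$, which is infinite cyclic. Hence $G_\zeta\cong\Z\rtimes\Z$, and we let $t_\zeta$ be the square of a generator of the second factor.

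Let $L_n$ be the line leaf of $\ell_n$ facing $\ell_{n+1}$, and let $\overline L_n$ be its closure in $\dd$. This is an arc with one endpoint at $\zeta$. The regular stable leaves which cross the unstable ray between $r_n$ and $r_{n+1}$ lie between $L_n$ and $L_{n+1}$, and they have two distinct ideal points other than $\zeta$. So the arcs $\overline L_n$ meet only at $\zeta$. We say that the side of $\overline L_n$ containing $L_{n+1}$ is {\em beyond} $\overline L_n$.

No point of $\dd-\{\zeta\}$ is beyond all the $\overline L_n$. Otherwise some stable leaf $m$ would be beyond all of them; for a point of $S$ this uses the density of $X$. Then every $\ell_n$ with $n>0$ would separate $\ell_0$ from $m$, and there would be infinitely many jumps between these two leaves. In the same way no point is before all the $\overline L_n$. So we can define
$$\pi_\zeta\colon\dd-\{\zeta\}\to\Z,\qquad \pi_\zeta(y)\ =\ \max\{\,n : y\text{ is on or beyond }\overline L_n\,\}.$$
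The element $t_\zeta$ changes $\pi_\zeta$ by a non zero constant. Hence it fixes no point other than $\zeta$.
\end{proof}

Since cusps are in $X$, they form finitely many orbits. The functions $\pi_\zeta$ will be used again in section 6.

\section{Construction of the semiconjugacy}

We now prove part (a) of the main theorem. One implication is immediate. If $h\rho'=\rho h$, then $h^{-1}(\zeta_i)$ is a point or a closed arc which is invariant under $\rho'(t_{\zeta_i})$, so this map has a fixed point. The converse is the following.

\begin{theorem}\label{stable}
For each $\eta>0$ there is a neighborhood $U$ of $\rho$ with this property: if $\rho'$ is in $U$ and every $\rho'(t_{\zeta_i})$ has a fixed point, then $\rho'$ is semiconjugate to $\rho$ by a map which is within $\eta$ of the identity.
\end{theorem}

\begin{proof}
Identify $S$ with $\R/\Z$. Let $\wt G$ be the group of pairs formed by an element $g$ of $G$ and a lift of $\rho(g)$ to $\R$. It is a central extension of $G$ by the integer translations, it is finitely presented, and it acts on $\R$.

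Suppose that $\rho'$ is close to $\rho$. For each generator of $\wt G$ choose the nearby lift of the corresponding map of $\rho'$. Each of the finitely many relators then acts as an integer translation close to the identity, so it acts trivially. We get an action $\wt\rho\,'$ of $\wt G$ on $\R$ which lifts $\rho'$, is unchanged on the integer translations, and tends to the original action as $\rho'$ tends to $\rho$.

Let $\wt X\subset\R$ be the preimage of $X$, and let $\xi_1,\dots,\xi_s$ represent its $\wt G$-orbits. We choose the representatives of the cusp orbits to be lifts of the $\zeta_i$. The stabilizer $P_i$ of $\xi_i$ projects isomorphically to the stabilizer in $G$ of the image of $\xi_i$.

\vskip .08in
\noindent
\underline{Claim} $-$ Given $\delta>0$, if $U$ is small enough then $\wt\rho\,'(P_i)$ fixes a point $\xi_i'$ of $I_i=[\xi_i-\delta,\xi_i+\delta]$, for every $i$.
\vskip .08in

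We may assume that $\delta$ is small. If $\xi_i$ does not project to a cusp, then by proposition \ref{attract} a generator of $P_i$ sends $I_i$ into its interior. This remains true for $\wt\rho\,'$, and gives the fixed point.

Suppose that $\xi_i$ projects to a cusp $\zeta$, and let $t$ be the lift of $t_\zeta$ in $P_i$. Its fixed set is $\xi_i+\Z$ and it moves each point by less than $1$. If $U$ is small then $\wt\rho\,'(t)$ also moves each point by less than $1$, and its fixed set lies in $I_i+\Z$. This fixed set is not empty, because $\rho'(t_\zeta)$ has a fixed point. Let $F$ be the part of it in $I_i$. The generators of $P_i$ and their inverses commute with $t$, and under $\wt\rho\,'$ they send $I_i$ into $(\xi_i-\frac12,\xi_i+\frac12)$. So they preserve $F$, and they fix $\xi_i'=\min F$. This proves the claim.

\vskip .08in
By the claim there is a well defined equivariant map
$$j\colon\wt X\to\R,\qquad j(g\,\xi_i)\ =\ \wt\rho\,'(g)\,\xi_i'.$$
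It commutes with integer translations. On any given finite subset of $\wt X$ it is as close as we wish to the inclusion, provided that $\delta$ and $U$ are small.

The lifts to $\R$ of basic arcs form finitely many $\wt G$-orbits. Choose $\delta$ and $U$ so that $j(a)<j(b)$ for one interval $[a,b]$ in each orbit. By equivariance the inequality holds for all lifts of basic arcs. By proposition \ref{tile} any interval with endpoints in $\wt X$ is a finite concatenation of such lifts. Hence $j$ is strictly increasing on all of $\wt X$.

Now define
$$\wt h(y)\ =\ \sup\{\,\xi\in\wt X : j(\xi)\leq y\,\}.$$
This map is non decreasing and $\wt h\circ\wt\rho\,'(g)=g\circ\wt h$ for all $g$ in $\wt G$. Since $\wt h(j(\xi))=\xi$, the image of $\wt h$ is dense, so $\wt h$ is continuous. It descends to a semiconjugacy $h$ from $\rho'$ to $\rho$. Finally, shrink $\delta$ and $U$ so that $j$ is very close to the inclusion on a very dense finite subset of $\wt X\cap[0,1]$. By monotonicity $h$ is then within $\eta$ of the identity.
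\end{proof}

Theorem \ref{stable} concerns actions near $\rho$, whereas rigidity concerns actions near any member of its class. The passage from one to the other is routine.

\begin{proposition}\label{open}
If there are no cusps, the set $\mathcal C$ of actions semiconjugate to $\rho$ is open, and it is a connected component of $\Hom(G,\Homeo(S))$.
\end{proposition}

\begin{proof}
Let $h\rho'=\rho h$, and let $h_n$ be homeomorphisms converging uniformly to $h$. Then $h_n\rho'(g)$ and $\rho(g)h_n$ have the same uniform limit, so $h_n\rho'h_n^{-1}$ converges to $\rho$. By theorem \ref{stable} the point $\rho$ is interior to $\mathcal C$. As $\mathcal C$ is invariant under conjugation, $\rho'$ is also interior to $\mathcal C$. The conjugacy class of $\rho'$ is connected and has $\rho$ in its closure, so $\mathcal C$ is connected. Finally a semiconjugacy class is closed, because it is characterized by the values of continuous rotation number invariants; see \cite{Gh,Ma-Wo}.
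\end{proof}

\begin{proof}[Proof of the corollaries]
By proposition \ref{cusp} an atoroidal manifold has no flows with cusps, so proposition \ref{open} applies. If two flows give the same component, one of the actions is semiconjugate to the other. Both are minimal, so the semiconjugacy is a homeomorphism. The flows are then orbit equivalent by \cite{BFM}. This proves corollary A.

A foliation as in corollary B has a transverse regulating pseudo-Anosov flow \cite{Cal,Fe2}. This flow has no perfect fits and is not a suspension Anosov flow \cite[Theorem G]{Fe4}, so it is not an $\R$-covered Anosov flow. The universal circle compactifies its orbit space \cite{Fe5}, and is equivariantly identified with $S$; see also \cite{LMT}. Now apply corollary A.
\end{proof}

\section{The case of cusps}

It remains to prove part (b). Fix a cusp $\zeta_0$ and let $Z$ be its orbit. Put $t_{g\zeta_0}=g\,t_{\zeta_0}g^{-1}$, which is well defined because $t_{\zeta_0}$ is central in $G_{\zeta_0}$. For $v$ in $Z$ and $x,y$ in $\dd-\{v\}$ let
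$$d_v(x,y)\ =\ |\pi_v(x)-\pi_v(y)|.$$
These functions are $G$-equivariant. We write $\ell_n(v)$ and $L_n(v)$ for the leaves and line leaves of proposition \ref{cusp} at the cusp $v$.

Given $\zeta$ in $Z$, choose a subray of each stable and unstable ray ending at $\zeta$, so that the choice is invariant under $t_\zeta$. If the subrays start far enough out, any two adjacent ones are the sides of a perfect fit rectangle. The union $H$ of these rectangles is a {\em horoball} at $\zeta$; compare \cite{Fe4}. It is closed in $\oo$ and invariant under $t_\zeta$. For $N\geq3$ the quotient $H/\langle t_\zeta^N\rangle$ is a cyclic union of rectangles around a missing vertex. In other words, it is a closed disk neighborhood of a singularity with at least $3$ prongs, with the singular point removed.

\begin{lemma}\label{proj}
Let $v,w$ be distinct points of $Z$.

{\rm 1)} The function $\pi_v$ varies by at most $1$ on any unstable segment, and on the closure in $\dd-\{v\}$ of any stable leaf.

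{\rm 2)} If $y$ is in a horoball at $w$, then $d_v(y,w)\leq3$.

{\rm 3)} If $E$ is the union of a compact subset of $\oo$ and finitely many stable leaves, then the diameter of $\pi_v(E)$ is bounded independently of $v$.

{\rm 4)} If $x\neq v,w$ and $d_v(x,w)\geq2$, then $d_w(x,v)\leq1$.

{\rm 5)} For any $x,y$ in $\oo\cup Z$, only finitely many $v\neq x,y$ satisfy $d_v(x,y)>5$.
\end{lemma}

\begin{proof}
An unstable segment cannot meet both $\ell_n(v)$ and $\ell_{n+1}(v)$. A stable leaf lies in the closed region between some $L_n(v)$ and $L_{n+1}(v)$. This gives 1). A point of a horoball at $w$ is joined to some $\ell_n(w)$ by a stable segment followed by an unstable one, so 2) follows from 1). Statement 3) also follows from 1), because a compact set is contained in a connected finite union of rectangles.

For 4), let $A$ be whichever of the sets $\{\pi_v\geq\pi_v(w)+2\}$ and $\{\pi_v\leq\pi_v(w)-2\}$ contains $x$. It is connected. By 1) it is disjoint from the closure of every $L_m(w)$, so $\pi_w$ is constant on $A$. Since $A$ contains some $L_n(v)$, another use of 1) shows that this constant is within $1$ of $\pi_w(v)$.

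For 5), choose stable leaves $m_x,m_y$ whose closures contain $x,y$. If $d_v(x,y)>5$, then by 1) two consecutive leaves $\ell_n(v),\ell_{n+1}(v)$ both separate $m_x$ from $m_y$. They form one of the finitely many jumps between $m_x$ and $m_y$, and $v$ is one of their finitely many ideal points.
\end{proof}

We use the following result of Clay and Mangahas \cite[Proposition 3.2]{Cl-Ma}, which builds on \cite{BBF,CMM}. They state it for the modified distances of a projection complex, which differ from the given ones by a bounded amount.

\begin{theorem}[Clay--Mangahas]\label{CM}
Let $G$ act on a set $Y$. Suppose that there are $G$-equivariant pseudometrics $d_v$ on $Y-\{v\}$, for $v$ in $Y$, and a constant $\theta$ so that
$$\min\{d_v(x,w),d_w(x,v)\}\leq\theta,\qquad \#\{\,v : d_v(x,y)>\theta\,\}<\infty$$
for all distinct $x,v,w$ and all $x,y$. For every $D$ there is $N_0$ with the following property. Let $R_v$ be subgroups of the stabilizers of the points $v$, with $gR_vg^{-1}=R_{gv}$ and $d_v(x,hx)\geq N_0$ for all $x\neq v$ and all $h\neq1$ in $R_v$. Let $K$ be the group generated by the $R_v$. There is a complexity function from $K$ to a well ordered set so that, if $k$ is in $K$ and $kx\neq x$, then there are $v$ in $Y$ and $h$ in $R_v$ such that $hk$ has smaller complexity than $k$, and either $v\in\{x,kx\}$ or $d_v(x,kx)>D$.
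\end{theorem}

Fix a point $o$ with trivial stabilizer in a horoball at $\zeta_0$, and let $Y=Z\cup Go$. For $v$ in $Go$ put $d_v=0$ and $R_v=\{1\}$. For $v$ in $Z$ put $R_v=\langle t_v^N\rangle$. By lemma \ref{proj}, the theorem applies with $\theta=5$ and with any given $D$, as soon as $N$ is large. The group $K$ is the normal closure of $t_{\zeta_0}^N$ in $G$.

\begin{lemma}\label{kernel}
Let $D\geq6$ and let $N$ be large.

{\rm 1)} If $x\in Y$, $k\in K$ and $d_v(x,kx)\leq D$ for all $v\neq x,kx$, then $kx=x$.

{\rm 2)} $K\cap G_\zeta=R_\zeta$ for every $\zeta$ in $Z$.
\end{lemma}

\begin{proof}
Fix $x$ and take a counterexample $k$ to 1) of least complexity. Theorem \ref{CM} gives $v$ and $h$, with $v\in\{x,kx\}$. If $v=kx$ then $hkx=kx$. If $v=x$ then $(x,hkx)=h(x,kx)$. In both cases $hk$ is a counterexample of smaller complexity, contradiction.

For 2) we may assume that $\zeta=\zeta_0$. Let $k\neq1$ be in $K\cap G_{\zeta_0}$, so that $ko\neq o$. Apply theorem \ref{CM} with $x=o$. The element $h$ is not trivial, so $v$ is in $Z$ and $d_v(o,ko)>D$. Both $o$ and $ko$ lie in horoballs at $\zeta_0$, so lemma \ref{proj}, 2) forces $v=\zeta_0$. Then $hk$ is an element of $K\cap G_{\zeta_0}$ of smaller complexity, and we conclude by induction.
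\end{proof}

\begin{proposition}\label{plane}
For $N$ large, $K$ acts freely and properly discontinuously on $\oo$. Each horoball at a point of $Z$ projects to a punctured disk neighborhood of an end of $\oo/K$. Adding a point at each of these ends produces a plane $\oo_N$, on which $G/K$ acts preserving orientation. The stable foliation induces a foliation of $\oo_N$ whose singularities have at least $3$ prongs.
\end{proposition}

\begin{proof}
Since $M$ is compact, there is a compact set $E_0\subset\oo$ containing $o$ so that the translates of its interior cover $\oo$. Let $c$ bound the diameters of all the sets $\pi_v(E_0)$. The same bound holds for every translate of $E_0$. Take $D\geq3c+6$.

Let $g,g'$ be in $G$ and $k,k'$ in $K$. If $kgE_0$ and $k'gE_0$ both meet $g'E_0$, then $d_v(kgo,k'go)\leq3c$ for all $v$. By lemma \ref{kernel} we get $kgo=k'go$, so $k=k'$. Hence the action of $K$ is free and properly discontinuous, and $\oo/K$ is a surface.

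Let $H$ be a horoball at $\zeta$. If $kH$ and $k'H$ both meet $g'E_0$, then $d_v(k\zeta,k'\zeta)\leq c+6$ for all $v\neq k\zeta,k'\zeta$. By lemma \ref{kernel} we get $k\zeta=k'\zeta$, and so $k^{-1}k'$ is in $R_\zeta$. Therefore the $K$-translates of $H$ are equal or disjoint and form a locally finite family, and $H/R_\zeta$ embeds in $\oo/K$ as a closed subset. It is a neighborhood of an isolated end. The set of ends obtained in this way is $G$-invariant, so $G/K$ acts on the filled surface $\oo_N$. The stable foliation extends to the added points with prong singularities.

The fundamental group of $\oo/K$ is $K$. It is generated by the groups $R_\zeta$, and these are generated by loops around the added points. So $\oo_N$ is simply connected. It is not a sphere, because all singularities of its foliation have negative index. Hence it is a plane.
\end{proof}

\begin{theorem}\label{flex}
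The action $\rho$ is a limit of actions in which $t_{\zeta_0}$ is non trivial and has finite order.
\end{theorem}

\begin{proof}
Let $r$ be a ray in a non periodic stable leaf, with ideal point $\xi$. The rays $gr$, $g\in G$, lie in distinct leaves. Their ideal points are also distinct, since by (F2) and (F3) a stable leaf which shares an ideal point with another stable leaf is periodic.

The image in $\oo_N$ of the leaf containing $gr$ is a regular leaf, because the prongs at the added points come from periodic leaves. In a foliated plane whose singularities have at least $3$ prongs, leaves are properly embedded, by the Poincar\'e--Bendixson argument. So the images of the rays $gr$ are disjoint proper rays in $\oo_N$, one for each element of $G/K$. Disjoint proper rays in an oriented plane are circularly ordered, and this order is invariant under orientation preserving homeomorphisms. We obtain a left invariant circular order on the countable group $G/K$. Its dynamical realization (see \cite{Ma-Ri}) is an action $\rho_N$ of $G$ on $S$ which is trivial on $K$, and has an orbit identified with $G/K$ in this order.

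Let $F$ be a finite subset of $G$ containing $1$ and $t_{\zeta_0}$. Choose a closed disk $\Delta$ in $\oo$ so that, after shortening, each ray $gr$ with $g$ in $F$ starts in $\partial\Delta$ and is otherwise disjoint from $\Delta$. Let $E$ be the union of $\Delta$, these rays and the point $o$. By lemma \ref{proj}, 3) we can choose $D$ so that every $\pi_v(E)$ has diameter at most $D/2$. Then choose $N$ large. If $k$ is in $K$ and $kE$ meets $E$, then $d_v(o,ko)\leq D$ for all $v$, so $k=1$. Hence $E$ injects in $\oo_N$.

Both in $\oo$ and in $\oo_N$, the circular order of these finitely many rays is the order of their starting points in the boundary of the disk. So the two orders agree. In $\oo$ it is also the order of the ideal points $g\xi$. After conjugating $\rho_N$ we can therefore assume that
$$\rho_N(g)\,\xi\ =\ \rho(g)\,\xi\qquad\text{for all } g \text{ in } F.$$
In particular $\rho_N(t_{\zeta_0})$ moves $\xi$, while its $N$-th power is the identity.

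If $g$ and $g'g$ are both in $F$, then $\rho_N(g')$ and $\rho(g')$ agree at the point $g\xi$. Now let $F$ exhaust $G$. The orbit of $\xi$ is dense by (F6) and the maps preserve circular order, so $\rho_N(g')$ converges uniformly to $\rho(g')$ for every $g'$ in $G$.
\end{proof}

A non trivial orientation preserving homeomorphism of the circle of finite order has no fixed point. So the actions $\rho_N$ are not semiconjugate to $\rho$, and $\rho$ is not rigid when there is a cusp. Together with theorem \ref{stable} and proposition \ref{open}, this proves the main theorem.

\end{document}
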